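\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\on}{\operatorname}

\title{Tate classes, abelian covers, and $p$-adic stationary phase}
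\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a prime, $A$ an abelian variety over a finitely generated field $k$ of characteristic zero, and $X\subset A$ a smooth subvariety with trivial stabilizer. We show that for almost every character $\chi$ of $\pi_1(A_{\bar k})$ of $p$-power order, the middle $p$-adic cohomology of $X$ twisted by $\chi$ is irreducible under every open subgroup of the Galois group of $k$. If $\on{End}(A_{\bar k})=\Z$, there are only finitely many exceptions. In that case the Tate classes of all codimensions, and in particular the Picard numbers, stabilize in the tower $[p^m]^{-1}(X)$. The proof uses a stationary phase formula, obtained from geometric Sen theory, on certain analytic curves in the space of characters.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the Galois action on the cohomology of the abelian covers of a fixed variety, and the question of whether these covers keep acquiring new algebraic cycles. Our main result (Theorem \ref{main}) says that for a smooth subvariety $X$ of an abelian variety, almost every character eigenspace in the $p$-power tower over $X$ has large Galois monodromy. It implies a Noether--Lefschetz theorem for the tower, in all codimensions (Corollary \ref{cor:tate}). Statements of this type have been accessible for a very general member of a family, where topological monodromy is available. The point here is that they hold for each individual $X$. The main new tool is a $p$-adic stationary phase formula (Theorem \ref{phase}), which relates the Galois action to the zeros of holomorphic $1$-forms on $X$.

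\subsection{Main results}
Let $k$ be a finitely generated extension of $\Q$, with absolute Galois group $G_k$. Let $A/k$ be an abelian variety of dimension $g$, and $X\subset A$ a smooth, geometrically connected closed subvariety of dimension $n\geqslant1$. The \emph{stabilizer} of $X$ is the group of $a\in A(\bar k)$ with $X+a=X$. A general $1$-form on $A$ has
$$e=(-1)^n\chi_{\mathrm{top}}(X)$$
zeros on $X$, all simple. As the form varies, these zeros are permuted by a geometric monodromy group $\Pi\subset\mathfrak{S}_e$. It is transitive, since the conormal bundle of $X$ is irreducible.

\begin{definition}
Let $p$ be a prime, $T=T_pA$, and $\widehat T$ the group of characters $T\to\Qpb^\times$ of finite order. A subset of $\widehat T$ is \emph{negligible} if it lies in a finite union of subgroups of the form $\{\chi\mid\chi(\gamma)=1\}$, with $0\neq\gamma\in T$.
\end{definition}

A negligible set contains $O(p^{(2g-1)m})$ of the $p^{2gm}$ characters of order dividing $p^m$.

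A finite order character $\chi$ of $\pi_1(A_{\bar k})$ defines a rank one $\Qpb$-local system $\cL_\chi$, and an open subgroup of $G_k$ acts on $H^n(X_{\bar k},\cL_\chi)$. The identity component of the Zariski closure of its image is the \emph{connected monodromy group}.

\begin{theorem}\label{main}
Suppose that $X$ has trivial stabilizer. Fix a prime $p$ and a finite order character $\psi$ of $\pi_1(A_{\bar k})$. There exist a connected semisimple group $S\subset\on{SL}_e$ and a negligible set $\Sigma\subset\widehat T$ with the following properties.
\begin{enumerate}
\item For $\chi\in\widehat T\setminus\Sigma$, the cohomology $H^i(X_{\bar k},\cL_{\psi\chi})$ vanishes unless $i=n$. In degree $n$ it has dimension $e$, and the derived group of its connected monodromy group is conjugate to $S$.
\item The $e$-dimensional representation of $S$ is nontrivial, irreducible and minuscule.
\item If $\Pi$ is doubly transitive, then $S=\on{SL}_e$. If $\Pi$ contains a transposition, then $S$ is $\on{SL}_e$, $\on{SO}_e$ or $\on{Sp}_e$.
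\item If $\on{End}(A_{\bar k})\otimes\Q_p$ is a division algebra, then $\Sigma$ is finite.
\end{enumerate}
\end{theorem}

Here \emph{minuscule} means that the weights form a single orbit of the Weyl group. Recall that an \emph{$\ell$-adic Tate class} on a variety $Y/k$ is an element of some $H^{2i}(Y_{\bar k},\Q_\ell(i))$ fixed by an open subgroup of $G_k$.

\begin{corollary}\label{cor:tate}
Suppose that $X$ has finite stabilizer, and let $X_m=[p^m]^{-1}(X)$.
\begin{enumerate}
\item The space of $\ell$-adic Tate classes on $X_m$ has dimension $O(p^{(2g-1)m})$, uniformly in $\ell$.
\item If $\on{End}(A_{\bar k})\otimes\Q_p$ is a division algebra, there is an $m_0$ such that, for all $m\geqslant m_0$ and all primes $\ell$, every $\ell$-adic Tate class on $X_m$ is pulled back from $X_{m_0}$.
\end{enumerate}
\end{corollary}

For comparison, the middle Betti number of $X_m$ is asymptotic to $ep^{2gm}$. In case (2) the Tate conjecture for the whole tower reduces to a single level. Every complex variety is defined over a finitely generated field, so the corollary also applies over $\mathbb{C}$. For instance, if $A$ is a complex abelian variety with $\on{End}(A)=\Z$ and $X\subsetneq A$ is \emph{any} smooth surface, the Picard numbers of the $X_m$ are bounded.

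\begin{corollary}\label{cor:curves}
Let $X/k$ be a smooth projective non-hyperelliptic curve of genus $g\geqslant3$. For all characters $\chi$ of $\pi_1(X_{\bar k})$ of $p$-power order outside a negligible set, the connected monodromy group of $H^1(X_{\bar k},\cL_\chi)$ contains $\on{SL}_{2g-2}$.
\end{corollary}

\begin{remark}
Some hypothesis is needed in Corollary \ref{cor:tate}(2). If $Y$ is a curve of genus at least two with Jacobian $J$, and $X=Y\times Y\subset J\times J$, then the graphs of deck transformations make the Picard numbers of the $X_m$ unbounded.
\end{remark}

\subsection{Relation to previous work}
Large \emph{topological} monodromy for the spaces $H^n(X,\cL_\chi)$, as $X$ moves in a family, was proved by Looijenga \cite{Loo} for curves, by Lawrence--Sawin \cite{LS} for hypersurfaces, and by Javanpeykar--Kr\"amer--Lehn--Maculan \cite{JKLM} for many subvarieties of high codimension. Hilbert irreducibility transfers such results to many members of the family, but says nothing about a prescribed member. For cyclic covers of the line, Zarhin \cite{Zar} controls the endomorphisms of the Jacobian when the Galois group of the branch points is large. We know of no earlier result like Theorem \ref{main} for an arbitrary fixed $X$.

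Boundedness of algebraic cycles in towers has mostly been studied for Mordell--Weil groups. Ellenberg \cite{Ell} asked whether ranks are bounded in $p$-adic towers of function fields, and obtained bounds from a large Galois image hypothesis. The recent preprint \cite{MW} treats Mordell--Weil groups over unramified abelian extensions using the Manin map. These works concern sections of abelian fibrations. Corollary \ref{cor:tate} answers the corresponding question for subvarieties of abelian varieties, where no fibration is present and the cycles have any codimension.

Several of the ideas we use come from elsewhere. The family of Koszul complexes over the space of $1$-forms is a standard tool of generic vanishing theory; see \cite{PS}. The torus in Step 3 of Section \ref{sec:main} is the arithmetic counterpart of the one which Kr\"amer \cite{Kra} constructs in convolution groups from the Gauss map. Galois homotheties were used to study spaces of local systems in \cite{Lit, EK}. Our input from $p$-adic Hodge theory is due to Scholze \cite{Sch}, Liu--Zhu \cite{LZ}, Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC}.

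\subsection{Outline of proof}
The spaces $H^n(X_{\bar k},\cL_{\psi\chi})$ are the fibers of a module over the Iwasawa algebra of $T$, on which $G_k$ acts semilinearly. It suffices to study the generic fiber $H$. We embed $k$ in a $p$-adic field $K$ and extend scalars to $\mathbb{C}_p$. The Hodge--Tate decomposition then places the space of $1$-forms inside the tangent space to the space of characters. Along these directions, in a formal neighborhood of a torsion character, $H$ becomes a line bundle on the conormal variety of $X$. That variety is irreducible, so we want to show that Galois-stable subspaces of $H$ are stable under its functions.

To do so we leave the formal neighborhood. A general $1$-form $\theta$ spans a line, whose preimage under the logarithm is a Galois-stable analytic curve of characters. Along this curve $H$ splits into lines indexed by the zeros $z$ of $\theta$, and Galois acts on the line at $z$ through the Kummer cocycle of $z$. An isomorphism between two of these lines would be an exponential function converging on the whole curve. For general $\theta$ this is impossible. So the lines are pairwise non-isomorphic, and every stable subspace is a sum of some of them.

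This gives irreducibility of the semilinear action. Applying the same decomposition to invariant tensors, together with a Galois homothety, produces a torus with distinct weights in the linear monodromy group. The theorem follows by specialization.

\section{Notation and preliminaries}
\subsection{Notation}
Until the proofs of the corollaries, $X$, $p$ and $\psi$ are as in Theorem \ref{main}. We may replace $k$ by a finite extension at any time, and we assume that $\cL_\psi$ is defined over $k$.

Let $O$ be the ring generated over $\Z_p$ by the values of $\psi$. Put $\Lambda=O[[T]]$, with fraction field $\cK$, and write $\br{\gamma}\in\Lambda$ for the element given by $\gamma\in T$. The group $G_k$ acts on $\Lambda$ by $O$-algebra automorphisms, with $\sigma\br{\gamma}=\br{\sigma\gamma}$. A property holds for \emph{general} $\chi\in\widehat T$ if it holds outside the zeros of a nonzero element of $\Lambda$. Such $\chi$ always exist.

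Let $\cL=\cL_\psi\otimes\varprojlim_m[p^m]_*\Z_p$. This is a rank one $\Lambda$-local system on $A_{\bar k}$ with a semilinear action of $G_k$, and its specialization at $\chi$ is $\cL_{\psi\chi}$. (The opposite sign convention replaces $\chi$ by $\chi^{-1}$, which changes nothing.) If $x$ is a point of $A$ over an extension $K$ of $k$, with Kummer cocycle $\kappa_x:G_K\to T$, then $\sigma\in G_K$ multiplies a generator of the stalk $\cL_x$ by an element of $O^\times\br{\kappa_x(\sigma)}$. We put
$$H_\Lambda=H^n(X_{\bar k},\cL),\qquad H=H_\Lambda\otimes_\Lambda\cK,\qquad N=\ker\bigl(G_k\to\on{GL}(T)\bigr).$$
The subgroup $N$ acts $\cK$-linearly on $H$.

Let $V=H^0(A,\Omega^1_A)$, viewed as an affine space, and let
$$\cN=\{(x,\theta)\in X\times V\mid \theta|_{T_xX}=0\}$$
be the conormal bundle. Choose a nonzero homogeneous polynomial $\Delta$ such that $\cN\to V$ is finite \'etale over $V^\circ=\{\Delta\neq0\}$. Write $\cN^\circ\to V^\circ$ for this cover, which has degree $e$.

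Fix an embedding $\bar k\subset\Qpb$, and a finite extension $K$ of $\Q_p$ containing $k$ and $O$. We will enlarge $K$ several times. Let $C=\mathbb{C}_p$, and let $\varepsilon$ be the cyclotomic character. We trivialize Tate twists by a generator of $\Z_p(1)$. The Hodge--Tate decomposition \cite{Tat} provides a $G_K$-equivariant projection $\Phi:T\otimes C\to\on{Lie}A\otimes C(1)$. For $\theta\in V_C$ put
$$\eta_\theta=\theta\circ\Phi:T\to C.$$
The map $\theta\mapsto\eta_\theta$ is a section of the Hodge--Tate map $\on{HT}:\on{Hom}(T,C)\to V_C$. For $\theta\in V(K)$ we have
\begin{equation}\label{eq:eta}
\eta_\theta(\sigma\gamma)=\varepsilon(\sigma)\,\sigma(\eta_\theta(\gamma))\qquad(\sigma\in G_K).
\end{equation}
Finally, set $T_0=T\cap\ker\Phi$ and $U=(T/T_0)\otimes\Q_p$.

\subsection{Basic properties}
We use the following known results.

\begin{proposition}\label{known}
\noindent
\begin{enumerate}
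\item The perfect complex $R\Gamma(X_{\bar k},\cL)$ has torsion cohomology outside degree $n$, and $\dim_\cK H=e\geqslant2$.
\item The common zeros in $\widehat T$ of an ideal of $\Lambda$ form a finite union of cosets of subgroups $T'^{\perp}=\{\chi\mid\chi(T')=1\}$, where the $T'$ are direct summands of $T$.
\item The image of $G_k$ in $\on{GL}(T)$ contains a scalar of infinite order.
\item If $\on{End}(A_{\bar k})\otimes\Q_p$ is a division algebra, every open subgroup of $G_k$ acts irreducibly on $T\otimes\Q_p$.
\end{enumerate}
\end{proposition}
\begin{proof}
The group ring of $H_1(A(\mathbb{C}),\Z)$ injects into $\Lambda$, so the vanishing in (1) is the generic vanishing theorem of \cite{KW}. By the same paper, a simple perverse sheaf of Euler characteristic $0$ has support invariant under a nonzero abelian subvariety, and one of Euler characteristic $1$ is supported at a point. Hence $e\geqslant2$. Part (2) is Monsky's theorem \cite{Mon}; see also \cite{Ser}. Part (3) is Bogomolov's theorem \cite{Bog}, which passes from number fields to $k$ by specialization. Part (4) follows from Faltings' semisimplicity and isogeny theorems \cite[Chapter VI]{FW}.
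\end{proof}

Let $\nu:X_{C,\mathrm{pro\acute{e}t}}\to X_{C,\mathrm{\acute{e}t}}$ be the projection for the rigid space $X_C$, and $\widehat\cO$ the completed structure sheaf. Given an affinoid $C$-algebra $B$ and a continuous $O$-algebra map $\Lambda\to B$, put
$$\cF_B=\cL\otimes_\Lambda(B\,\widehat\otimes_C\,\widehat\cO),\qquad
\theta_B=\on{HT}\bigl(\gamma\mapsto\log\br{\gamma}\bigr)\in V_C\otimes_C B.$$

\begin{proposition}\label{hodge}
\noindent
\begin{enumerate}
\item Suppose $B$ is Artinian local, with residual character of finite order. There is a line bundle $\cM_B$ on $X_B$ such that
$$R\nu_*\cF_B\simeq(\cM_B\otimes\Omega_X^\bullet,\ \theta_B\wedge),$$
and the hypercohomology of this complex is $R\Gamma(X_{\bar k},\cL)\otimes^L_\Lambda B$. These identifications are compatible with passage to quotients of $B$.
\item For any $B$ there is an $\cO_X\otimes B$-linear isomorphism
$$R^n\nu_*\cF_B\simeq\nu_*\on{coker}\bigl(\theta_B\wedge:\cF_B\otimes\Omega^{n-1}_X\to\cF_B\otimes\Omega^n_X\bigr)(-n).$$
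It is functorial in $B$. It is $G_K$-equivariant when $G_K$ acts semilinearly on $B$, compatibly with its action on $\Lambda$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) This is the unipotent case of the $p$-adic Simpson correspondence; compare \cite[Theorem 2.1]{LZ}. Let $\cO\mathbb{C}=\on{gr}^0\cO\mathbb{B}_{\mathrm{dR}}$. By \cite[\S6]{Sch}, the complex $\cO\mathbb{C}\otimes\Omega_X^\bullet$ resolves $\widehat\cO$, and $R\nu_*\cO\mathbb{C}=\cO_{X_C}$. The sheaf $\cF_B$ is an iterated extension of copies of $\cM_C\otimes\widehat\cO$, where $\cM_C$ is a torsion line bundle. By induction on the length of $B$, the complex $\cM_B=R\nu_*(\cF_B\otimes\cO\mathbb{C})$ is therefore a line bundle on $X_B$, and the resolution equips it with a Higgs field.

A class $\lambda\in\on{Hom}(T,C)$ is locally on $X$ the coboundary of a section of $\cO\mathbb{C}$ with derivative $\pm\on{HT}(\lambda)$. Exponentiating shows that the Higgs field is $\pm\theta_B$, and the sign does not affect the complex up to isomorphism. The assertion on hypercohomology follows by the same induction from the primitive comparison theorem \cite[Theorem 5.1]{Sch}.

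(2) An open subgroup of $T$ acts trivially modulo $p$ on a lattice in $B$. So $\cF_B$ is a relative locally analytic ON Banach sheaf in the sense of \cite{RC}. By \cite[Theorem 1.0.3]{RC}, such a sheaf $\cF$ has a functorial, Galois-equivariant Higgs field, and $R^i\nu_*\cF$ is naturally $\nu_*$ of the $i$-th cohomology sheaf of its Higgs complex. By \cite[Theorem 1.0.4]{RC}, for a sheaf coming from a representation of $T$, this field is obtained from the action of $\on{Lie}T$ through a linear map independent of the representation. Testing on two-dimensional unipotent representations identifies that map with $\pm\on{HT}$. Thus the field of $\cF_B$ is $\pm\theta_B$. Now take $i=n$.
\end{proof}

We also need the standard fact that Zariski density in a semisimple group is an open condition.

\begin{lemma}\label{specialize}
Let $S$ be a split connected semisimple group over $\Q$, and $B$ a domain containing $\Q$. Let $\Gamma\subset S(B)$ be a subgroup which is Zariski dense over $\on{Frac}B$. There is a nonzero $b\in B$ such that the image of $\Gamma$ under any homomorphism $B[1/b]\to\Qpb$ is Zariski dense.
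\end{lemma}
\begin{proof}
Let $S_i$ be the simple factors of the adjoint group, with Lie algebras $\mathfrak{s}_i$. By Jordan's theorem, irreducible representations of finite subgroups of $S_i$ have bounded dimension. Choose an irreducible representation $P_i$ of $S_i$ of larger dimension.

Suppose a closed subgroup of $S$ acts irreducibly on all $P_i$, all $\mathfrak{s}_i$, and all $\mathfrak{s}_i\otimes\mathfrak{s}_j$ with $i\neq j$. Its image in $S_i$ is infinite, so its Lie algebra surjects onto $\mathfrak{s}_i$. The image of its Lie algebra in $\mathfrak{s}_i\oplus\mathfrak{s}_j$ is not the graph of an isomorphism, since that would give an invariant line in $\mathfrak{s}_i\otimes\mathfrak{s}_j$. By Goursat's lemma the subgroup is $S$.

On each of these finitely many representations, Burnside's theorem gives elements of $\Gamma$ forming a basis of the endomorphism algebra over $\on{Frac}B$. Take for $b$ the product of the determinants of these bases.
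\end{proof}

\section{Stationary phase}
In this section we fix $\chi_0\in\widehat T$, with kernel $\fp\subset\Lambda$, such that $R\Gamma(X_{\bar k},\cL)_\fp$ is a free module $H_\fp$ placed in degree $n$. This holds for general $\chi_0$. We enlarge $K$ so that $G_K$ fixes $\chi_0$ and its values.

\subsection{Some lemmas}
Let $R$ be the completed local ring of $V_C$ at the origin. Regarding $\eta_\theta(\gamma)$ as a linear function of $\theta$, we obtain a homomorphism
$$\Lambda_\fp\to R,\qquad\br{\gamma}\mapsto\chi_0(\gamma)\exp(\eta_\theta(\gamma)).$$
Put $R^\circ=R[1/\Delta]$, and let $\cA$ be the finite \'etale $R^\circ$-algebra obtained from $\cN^\circ\to V^\circ$ by base change.

\begin{lemma}\label{formal}
There is a line bundle $\cM$ on $X_R$ such that
$$H_\fp\otimes R=\Gamma(\cN\times_V\on{Spec}R,\ \cM\otimes\Omega^n_X).$$
In particular $H_\fp\otimes R^\circ$ is an invertible $\cA$-module.
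\end{lemma}
\begin{proof}
Apply Proposition \ref{hodge}(1) to the Artinian quotients of $R$. Grothendieck's existence theorem and the theorem on formal functions give a line bundle $\cM$ with
$$H_\fp\otimes R=\mathbb{H}^n\bigl(X_R,(\cM\otimes\Omega_X^\bullet,\theta\wedge)\bigr),$$
where $\theta$ is the tautological $1$-form. Its zero scheme in $X\times V$ is $\cN$, which is smooth of codimension $n$. So this Koszul complex has cohomology only in degree $n$, where it is the restriction of $\cM\otimes\Omega_X^n$ to the zero scheme.
\end{proof}

For $\theta\in V^\circ(K)$, let $Z(\theta)\subset X(\overline K)$ be the set of zeros of $\theta$. Restriction to the line $\{c\theta\}$ gives a map $R^\circ\to C((c))$, and $\cA\otimes C((c))=C((c))^{Z(\theta)}$. Hence Lemma \ref{formal} gives a decomposition into lines
\begin{equation}\label{eq:formal}
H_\fp\otimes C((c))=\bigoplus_{z\in Z(\theta)}H_z.
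\end{equation}

We will continue this decomposition analytically. Consider the rigid curve over $C$
$$\{(\chi,c)\mid \chi\in\on{Hom}_{\mathrm{cont}}(T,C^\times),\ c\in\mathbb{A}^1,\ \log\chi=c\,\eta_\theta\}.$$
It is an \'etale $\widehat T$-torsor over the $c$-line, and over each closed disc it is a disjoint union of finite \'etale covers. Let $Y_\theta$ be its connected component through $(\chi_0,0)$, and let $F_\theta$ be the fraction field of $\cO(Y_\theta)$. By \eqref{eq:eta}, the group $G_K$ acts $C$-semilinearly on $F_\theta$, with
$$\sigma\br{\gamma}=\br{\sigma\gamma},\qquad\sigma c=\varepsilon(\sigma)c.$$
We have equivariant maps $\Lambda_\fp\to F_\theta\hookrightarrow C((c))$, the second being Laurent expansion at $(\chi_0,0)$.

\begin{lemma}\label{exponential}
Suppose $\ker\eta_\theta=T_0$. Let $\kappa:G_K\to T$ be a continuous cocycle. If there is a nonzero $f\in F_\theta$ with $\sigma f\in C^\times\br{\kappa(\sigma)}f$ for all $\sigma\in G_K$, then the class of $\kappa$ in $H^1(K,U)$ is zero.
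\end{lemma}
\begin{proof}
Write $\eta=\eta_\theta$. Logarithmic differentiation gives
$$\sigma(df/f)-df/f=\eta(\kappa(\sigma))\,dc.$$
Expand $df/f=\sum_i\beta_ic^i\,dc$. For $i\neq0$, the coefficient $\beta_i$ defines an invariant of $C(i+1)$. By Tate's theorem \cite{Tat} it vanishes unless $i=-1$. The residue $\beta_{-1}$ is an integer $j$, and $\beta=\beta_0$ satisfies
\begin{equation}\label{eq:beta}
\varepsilon(\sigma)\sigma(\beta)-\beta=\eta(\kappa(\sigma)).
\end{equation}
Thus $h=c^{-j}f$ satisfies $dh/h=\beta\,dc$ on all of $Y_\theta$. In particular $h$ has no zeros or poles.

Let $\Xi\subset\widehat T$ be the stabilizer of $Y_\theta$, so that $Y_\theta\to\mathbb{A}^1$ is a $\Xi$-torsor. Translation by an element of $\Xi$ preserves the differential equation, and so multiplies $h$ by a constant. These constants form a character of $\Xi$. By Pontryagin duality it is evaluation at some $\gamma\in T$. Then $h/\br{\gamma}$ descends to a nowhere vanishing entire function on $\mathbb{A}^1_C$, and such a function is constant. Hence $\beta=\eta(\gamma)$. By \eqref{eq:eta} and \eqref{eq:beta}, the cocycle $\kappa(\sigma)-(\sigma\gamma-\gamma)$ takes values in $\ker\eta=T_0$.
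\end{proof}

\begin{definition}
Suppose $\ker\eta_\theta=T_0$. An $F_\theta$-line with a semilinear $G_K$-action has \emph{type} $\xi\in H^1(K,U)$ if it has a generator $v$ with $\sigma v\in C^\times\br{\kappa(\sigma)}v$ for all $\sigma$, where $\kappa:G_K\to T$ is a continuous cocycle of class $\xi$.
\end{definition}

By Lemma \ref{exponential}, a line has at most one type. So lines of different types are not isomorphic.

We next find forms $\theta$ for which the relevant types are nonzero. For $r\geqslant1$, let $\cN_r$ be the $2r$-fold fiber power of $\cN^\circ$ over $V^\circ$, and define
$$y:\cN_r\to A,\qquad(z_1,z_1',\dots,z_r,z_r';\theta)\mapsto\sum_i(z_i-z_i').$$
Call a geometric component of $\cN_r$ \emph{constant} if $y$ is constant on it. Every component of $\cN_1$ dominates $X$ under either projection. If $y$ takes the constant value $a$ on it, then $X+a=X$, so $a=0$. Hence \emph{the diagonal is the only constant component of $\cN_1$}.

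\begin{lemma}\label{good}
Fix $r\geqslant1$. After enlarging $K$, there is a Zariski dense set $\Theta\subset V^\circ(K)$ such that every $\theta\in\Theta$ has the following properties.
\begin{enumerate}
\item The points of $Z(\theta)$ are $K$-rational.
\item $\ker\eta_\theta=T_0$.
\item If $w$ is a point above $\theta$ on a non-constant component of $\cN_1$ or $\cN_r$, then $\kappa_{y(w)}$ has nonzero class in $H^1(K,U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Enlarge $K$ so that $d=[K:\Q_p]>2g$, and so that some $\theta_1\in V^\circ(K)$ has $K$-rational zeros. On a small ball $\Omega\subset V^\circ(K)$ about $\theta_1$, the zeros are $K$-analytic functions of $\theta$. This gives (1). We show that (2) and (3) fail only on nowhere dense subsets of $\Omega$.

If $\gamma\in T\setminus T_0$, the map $\theta\mapsto\eta_\theta(\gamma)$ on $V(K)$ is $K$-linear and nonzero. So it has rank at least $d$ over $\Q_p$. Regard $T\otimes\Q_p$ and $V(K)$ as affine spaces over $\Q_p$. Above the open set of $\gamma$ where this rank is at least $d$, the bilinear equations $\eta_\theta(\gamma)=0$ define a variety of dimension at most $2g+gd-d<gd$. Its projection to $V(K)$ lies in a proper algebraic subset, outside which (2) holds.

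For (3) we use the Bloch--Kato exponential \cite[\S3]{BK}. For a de Rham representation $P$, this is a functorial map
$$\exp_P:D_{\mathrm{dR}}(P)/\on{Fil}^0\to H^1(K,P),$$
whose kernel is a quotient of $D_{\mathrm{cris}}(P)^{\varphi=1}$ and so has $\Q_p$-dimension at most $\dim P$. For $P=T\otimes\Q_p$ the source is $\on{Lie}A_K$, and $\exp_P(\log x)$ is the class of $\kappa_x$. All Hodge--Tate weights of $T_0$ are zero, so the source of $\exp_U$ is also $\on{Lie}A_K$. Consequently $\kappa_x$ vanishes in $H^1(K,U)$ exactly when $\log x$ lies in $Q=\ker\exp_U$, and $\dim_{\Q_p}Q\leqslant2g$.

Let $w(\theta)$ be one of the finitely many analytic sections over $\Omega$ of a non-constant component. The image under $w$ of any nonempty open subset of $\Omega$ is Zariski dense in that component. So the $K$-analytic map $\theta\mapsto\log y(w(\theta))$ is nowhere locally constant, and its differential is nonzero on a dense open set. Near any point of that set, its composite with a suitable $K$-linear form $\lambda$ is an open map to $K$. Since $d>2g$, the subspace $\lambda(Q)$ is nowhere dense in $K$. Hence the preimage of $Q$ is nowhere dense in $\Omega$.
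\end{proof}

\subsection{The stationary phase theorem}

\begin{theorem}[$p$-adic stationary phase]\label{phase}
Let $\theta\in V^\circ(K)$ have $K$-rational zeros. Then $H_\fp\otimes F_\theta$ has a basis $(v_z)_{z\in Z(\theta)}$ such that
$$\sigma v_z\in C^\times\br{\kappa_z(\sigma)}\,v_z\qquad(\sigma\in G_K),$$
and such that the Laurent expansion of $v_z$ spans the line $H_z$ of \eqref{eq:formal}.
\end{theorem}
\begin{proof}
The curve $Y_\theta$ is exhausted by the connected components through $(\chi_0,0)$ of the loci $|c|\leqslant p^j$. These are $G_K$-stable affinoids. Let $B$ be the ring of functions on one of them, or one of the rings $C[c]/c^j$. In either case $\theta_B=c\theta$.

This form vanishes at $z\in Z(\theta)$. So a section of the cokernel in Proposition \ref{hodge}(2) can be evaluated at $z$. We get an $\cO_X\otimes B$-linear map to a skyscraper sheaf at $z$,
$$\rho_{z,B}:R^n\nu_*\cF_B\longrightarrow(\cL_z\otimes_\Lambda B)\otimes_K\Omega_X^n|_z(-n),$$
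which is functorial in $B$ and $G_K$-equivariant. Compose it with
$$H_\Lambda\to H^n(X_{C,\mathrm{pro\acute{e}t}},\cF_B)\to H^0(X_C,R^n\nu_*\cF_B),$$
and pass to the limit over the affinoids. The result is an equivariant $F_\theta$-linear map
$$\rho:H_\fp\otimes F_\theta\longrightarrow\bigoplus_{z\in Z(\theta)}(\cL_z\otimes_\Lambda F_\theta)\otimes_K\Omega_X^n|_z(-n).$$

We compute its Laurent expansion by taking $B=C[c]/c^j$. By Proposition \ref{hodge}(1), the sheaf $R^n\nu_*\cF_B$ is then the restriction of $\cM_B\otimes\Omega_X^n$ to the zero scheme of $c\theta$. By linearity, $\rho_{z,B}$ factors through the fiber of this sheaf at $z$, which is a free $B$-module of rank one. For $j=1$ we have $\theta_B=0$, and $\rho_{z,B}$ is evaluation of the line bundle $\cM_C\otimes\Omega^n_X$ at $z$, up to an isomorphism. So it is surjective. By Nakayama's lemma, $\rho_{z,B}$ induces an isomorphism on the fiber at $z$ for every $j$.

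Letting $j\to\infty$, we find that the $z$-component of $\rho$ is evaluation at $z$ of the sections in Lemma \ref{formal}, up to a unit of $C[[c]]$. After inverting $c$, this evaluation is the projection onto $H_z$. Therefore $\rho$ is an isomorphism, and it induces the decomposition \eqref{eq:formal}. Take for $v_z$ the preimage of a generator of $\cL_z\otimes\Omega_X^n|_z(-n)$.
\end{proof}

For a subspace $W$ of $H$ or of $\on{End}(H)^{\otimes r}$, write $W_\fp$ for its intersection with $H_\fp$ or $\on{End}(H_\fp)^{\otimes r}$. Given $W$, this is a direct summand for general $\chi_0$. By Lemma \ref{formal}, we may view $\on{End}(H_\fp)^{\otimes r}\otimes R^\circ$ as a line bundle on $\cN_r\times_{V^\circ}\on{Spec}R^\circ$. Put
$$I_r=\bigl(\on{End}(H)^{\otimes r}\bigr)^N.$$

\begin{corollary}\label{transfer}
\noindent
\begin{enumerate}
\item Let $W\subset H$ be a $G_k$-stable subspace such that $W_\fp$ is a direct summand. Then $W_\fp\otimes R^\circ$ is an $\cA$-submodule of $H_\fp\otimes R^\circ$.
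\item Suppose $I_{r,\fp}$ is a direct summand. Then $I_{r,\fp}\otimes R^\circ$ is supported on the constant components of $\cN_r$.
\end{enumerate}
\end{corollary}
\begin{proof}
Take $\Theta$ from Lemma \ref{good}. An element of $R^\circ$ which vanishes on the line $\{c\theta\}$ for every $\theta\in\Theta$ is zero, as one sees by clearing denominators and considering homogeneous components. Both assertions say that a map between free $R^\circ$-modules vanishes. So we may check them over $C((c))$, for each $\theta\in\Theta$.

(1) By Theorem \ref{phase} and Lemma \ref{good}(3), the space $H_\fp\otimes F_\theta$ is a direct sum of lines of distinct types. The stable subspace $W_\fp\otimes F_\theta$ is therefore a sum of some of these lines. Thus $W_\fp\otimes C((c))$ is a sum of some of the $H_z$, and is stable under $\cA$.

(2) The space $\on{End}(H_\fp)^{\otimes r}\otimes F_\theta$ is a direct sum of lines indexed by the points $w\in\cN_r$ above $\theta$. The type of the line at $w$ is the class of $\kappa_{y(w)}$. So the stable subspace $J=I_{r,\fp}\otimes F_\theta$ is a sum of stable lines, and the stable lines in $J$ have only finitely many types.

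Choose $\tau\in G_k$ acting on $T$ as a scalar $a$ of infinite order. Replacing $\tau$ by a power, we may assume $\chi_0^a=\chi_0$. The group $G_k$ acts on $I_r$ through $G_k/N\subset\on{GL}(T)$, in which $\tau$ is central. The map $(\chi,c)\mapsto(\chi^a,ac)$ preserves $Y_\theta$. It induces a $C$-linear automorphism $\alpha$ of $F_\theta$, which commutes with $G_K$ and is compatible with the action of $\tau$ on $\Lambda_\fp$.

Hence $\tau\otimes\alpha$ is an $\alpha$-semilinear automorphism of $J$ commuting with $G_K$. It takes a line of type $\xi$ to a line of type $a\xi$. A finite subset of a $\Q_p$-vector space which is stable under multiplication by $a$ lies in $\{0\}$. So $J$ lies in the sum of the lines of type zero. By Lemma \ref{good}(3), these all belong to constant components.
\end{proof}

\section{Main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{main}]
Let $L=\on{Frac}R$. The cover $\cN^\circ\to V^\circ$ is pulled back from a connected cover of an open subset of the projective space $\mathbb{P}V$. Choosing a linear coordinate $c$ on $V$ embeds $L$ in $C(\mathbb{P}V)((c))$, so $C(\mathbb{P}V)$ is algebraically closed in $L$. It follows that $E=\cA\otimes_{R^\circ}L$ is a field, and that $\on{Gal}(\bar L/L)$ permutes the zeros $z_1,\dots,z_e\in X(\bar L)$ of the tautological form through the whole group $\Pi$. In each of the first three steps we make a new general choice of $\chi_0$.

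\medskip\noindent\emph{Step 1: the semilinear action is irreducible.}
Let $W\subset H$ be a $G_k$-stable subspace. By Lemma \ref{formal} and Corollary \ref{transfer}(1), the space $W_\fp\otimes L$ is an $E$-subspace of the $E$-line $H_\fp\otimes L$. Hence $W=0$ or $W=H$.

Since $N$ is normal in $G_k$, the socle of the $\cK[N]$-module $H$ is $G_k$-stable. So $H$ is a semisimple representation of $N$, and the Zariski closure $M$ of the image of $N$ in $\on{GL}(H)$ is reductive. This applies to every finite extension of $k$. We pass to one for which $M$ is connected, and let $S$ be the derived group of $M$.

\medskip\noindent\emph{Step 2: $S$ is absolutely irreducible.}
The algebra $I_1=\on{End}_N(H)$ is semisimple, so $I_{1,\fp}$ is a separable $\Lambda_\fp$-algebra for general $\chi_0$. The ring $R$ is complete local with algebraically closed residue field. Thus $I_{1,\fp}\otimes R$ is a product of matrix algebras over $R$.

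The diagonal is the only constant component of $\cN_1$. By Corollary \ref{transfer}(2), the algebra $I_{1,\fp}\otimes R$ therefore embeds in the field $E$. So it has rank one. This shows that $M$ acts absolutely irreducibly. Its center consists of scalars, so $S$ also acts absolutely irreducibly. As $e\geqslant2$, the group $S$ is nontrivial.

\medskip\noindent\emph{Step 3: the weights of $S$.}
A reductive subgroup of $\on{PGL}(H)$ is determined by its tensor invariants. So for some $r$, the group $\Gm S$ is the pointwise stabilizer of $I_r$ in $\on{GL}(H)$. For general $\chi_0$, the group $S$ extends to a semisimple subgroup scheme of $\on{GL}(H_\fp)$ with the same property. Its root datum and representation are the same on all geometric fibers, so we may study them over $\bar L$.

The space $H_\fp\otimes\bar L$ is a direct sum of lines indexed by $z_1,\dots,z_e$. Let $D$ be the group of diagonal matrices $(d_1,\dots,d_e)$ such that
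$$\prod_i d_i^{m_i}=1\quad\text{whenever}\quad\sum_i m_i=0\ \text{ and }\ \sum_i m_iz_i\in A(C).$$
This is a torus, because $A(\bar L)/A(C)$ is torsion-free. Its characters $d_i$ are distinct, because $z_i-z_j\notin A(C)$ for $i\neq j$. By Corollary \ref{transfer}(2), the torus $D$ fixes $I_{r,\fp}\otimes\bar L$, so $D\subset\Gm S$.

The centralizer of $D$ in $\Gm S$ is connected, and it is the group of all diagonal elements of $\Gm S$. It is thus a maximal torus, and it is defined over $L$. Consequently $\Pi$ acts by automorphisms of the root datum of $S$, permuting the $e$ distinct weights transitively. All weights therefore have the length of the highest weight, and so lie in its Weyl orbit. This proves (2).

Let $\mathfrak{t}\subset\Q^e$ be the rational cocharacter space of the diagonal maximal torus of $S$. It is $\Pi$-stable, lies in the sum-zero hyperplane, and separates the coordinates. If $\Pi$ is doubly transitive, this hyperplane is an irreducible representation of $\Pi$, and so equals $\mathfrak{t}$. Then $S$ is an irreducible connected subgroup of $\on{SL}_e$ containing the diagonal torus, and $S=\on{SL}_e$.

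If $\Pi$ contains the transposition $(ij)$, choose $v\in\mathfrak{t}$ with $v_i\neq v_j$. Then $v-(ij)v$ is a nonzero multiple of $(1,-1,0,\dots,0)$, up to order. An irreducible semisimple Lie algebra containing this diagonal matrix is $\mathfrak{sl}_e$, $\mathfrak{so}_e$ or $\mathfrak{sp}_e$ \cite[Chapter 1]{Kat}. This proves (3).

\medskip\noindent\emph{Step 4: specialization.}
Over a finite extension of $\cK$, the group $S$ is conjugate to a split subgroup of $\on{SL}_e$ defined over $\Q$, which we again call $S$. Spread this out to a domain $B$ which is finite and free over $\Lambda[1/pf]$, for a suitable $f\neq0$. The commutator subgroup $[N,N]$ maps to $S(B)$ with Zariski dense image. Apply Lemma \ref{specialize} and take the norm of the element $b$. With Proposition \ref{known}(1), we find that for general $\chi$ the cohomology of $\cL_{\psi\chi}$ is concentrated in degree $n$, where $[N,N]$ acts with Zariski closure $S$.

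The stabilizer of $\chi$ in $G_k$ contains and normalizes $[N,N]$, so its image normalizes $S$. As $S$ is irreducible, the identity component of the normalizer of $S$ is $\Gm S$. The connected monodromy group therefore lies between $S$ and $\Gm S$.

Let $\Sigma$ be the set of all $\chi\in\widehat T$ for which the conclusion of (1) fails. We have shown that a nonzero element of $\Lambda$ vanishes on $\Sigma$. By Proposition \ref{known}(2), the set $\Sigma$ is negligible.

\medskip\noindent\emph{Step 5: finiteness.}
The set $\Sigma$ is $G_k$-stable. So is the set $\overline\Sigma\subset\widehat T$ of common zeros of the elements of $\Lambda$ vanishing on $\Sigma$. Write $\overline\Sigma$ as an irredundant finite union of cosets of groups $T'^\perp$, with each $T'$ a nonzero direct summand of $T$. Counting characters of bounded order shows that such a coset is not a finite union of smaller ones. So the decomposition is unique, and an open subgroup of $G_k$ preserves each $T'$. Under the hypothesis of (4), Proposition \ref{known}(4) forces $T'=T$. Each coset is then a single character, and $\Sigma$ is finite.
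\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tate}]
Let $X'\subset A'$ be the quotient of $X\subset A$ by the stabilizer of $X$. Then $X'$ is smooth with trivial stabilizer, and $X_m\to X'$ is an abelian \'etale cover. The cohomology of $X_m$ is the direct sum of the spaces $H^*(X'_{\bar k},\cL_{\psi\chi})$ over the characters of this cover. Here $\psi$ lies in a fixed finite set of characters of order prime to $p$, and $\chi$ has order dividing $p^{m+j}$ for a fixed $j$. These spaces have bounded dimension. Both assertions therefore follow from Theorem \ref{main}, once we show that a non-exceptional character contributes no $\ell$-adic Tate classes for any $\ell$.

Only degree $n$ matters, and we may assume $n$ is even. Enlarge $k$ so that the deck transformations are rational and the monodromy group of $P=H^n(X'_{\bar k},\cL_{\psi\chi})(n/2)$ is connected. This group contains $S$, which has no zero weight on $P$. So the elements with a given eigenvalue form a proper closed subset. Eigenvalues of elements of $G_k$ on $P$ have bounded degree over $\Q_p$, and hence include only finitely many roots of unity.

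By Chebotarev's theorem there are Frobenius elements, at closed points of good reduction of infinitely many residue characteristics, which have no root of unity as an eigenvalue on $P$. Their characteristic polynomials on the $\psi\chi$-eigenspace have cyclotomic coefficients and are independent of $\ell$ \cite{KM}. A nonzero Tate class would be fixed by a power of each Frobenius element, so none exists.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curves}]
After extending $k$, embed $X$ in its Jacobian. A translation preserving $X$ acts trivially on its $1$-forms. It is then the identity on the canonical curve, so the stabilizer is trivial. The zeros of a $1$-form are a hyperplane section of the canonical curve, and the uniform position theorem \cite[Chapter III, \S1]{ACGH} gives $\Pi=\mathfrak{S}_{2g-2}$. Now apply Theorem \ref{main}(3).
\end{proof}

\section{Remarks and extensions}
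\subsection{Convolution groups}
The perverse sheaf $\Qpb[n]$ on $X$ generates a Tannakian category under convolution on $A$. Its Tannaka group $G_X$ acts irreducibly on $H^n(X_{\bar k},\cL_\chi)$ for generic $\chi$ \cite{KW}. The Galois action normalizes $G_X$ (compare \cite{LS}), so $S$ lies in the derived group of $G_X^0$. Theorem \ref{main} gives equality when $\Pi$ is doubly transitive. We have not proved equality in general.

\begin{question}
Is $S$ always the derived group of $G_X^0$? In particular, is it independent of $p$ and $\psi$?
\end{question}

\subsection{Other questions}
Our argument fixes the prime-to-$p$ part of the character, and it gives no bound for the level $m_0$ in Corollary \ref{cor:tate}.

\begin{question}
Suppose $A$ is geometrically simple and $X$ has trivial stabilizer. Is $H^n(X_{\bar k},\cL_\chi)$ free of Tate classes for all but finitely many characters $\chi$ of arbitrary finite order?
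\end{question}

Corollary \ref{cor:tate} controls algebraic classes and absolute Hodge classes, since both give Tate classes. It does not control arbitrary Hodge classes. The Hodge conjecture predicts that these stabilize in the tower as well, and a proof of this by Hodge theory would be of interest.

\end{document}
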